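\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\eb{\varepsilon}
\def\divv{\operatorname{div}}
\def\Ob{\mathcal O}

\title[Infinitely many degrees of freedom in an exterior domain]{Infinitely many degrees of freedom for the 2D Navier--Stokes equations in an exterior domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Navier--Stokes equations with time-independent data are studied outside an arbitrary smooth plane obstacle. It is shown that they need not have a finite-dimensional attractor, even when the Reynolds number is arbitrarily small and the flow is driven only by a tangential motion of the wall, or only by a compactly supported force. The cause is a geometric sequence of positive eigenvalues of the linearization at a spiral stationary flow. It is also proved that, for a fixed small force, the dimension of the classical global attractor may tend to infinity as a bounded domain expands.
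\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Hopf \cite{Hopf} conjectured that a viscous flow under stationary external conditions is eventually described by finitely many parameters, and by a single stationary state if the viscosity is large. For the plane Navier--Stokes system
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+(u,\nabla)u+\nabla p=\Delta u+f,\quad \divv u=0\quad\text{in }\Omega,\\
u|_{\partial\Omega}=b,\quad b\cdot n=0,
\end{cases}
\end{equation}
the conjecture is now usually understood as the existence of a finite-dimensional attractor. In this form it is true in bounded domains, see \cite{FP,Lad,BV,Tem} and, for moving walls, \cite{MW}. More generally, every compact negatively invariant set is then finite-dimensional by the theorems of Mallet-Paret and Ma\~n\'e \cite{MP,Mane}.

The theory has been extended to strips and channels \cite{Ab,Bab}, to all domains in which the Poincar\'e inequality holds \cite{Rosa}, and to the whole plane in the presence of Ekman friction \cite{IPZ}. Infinite-dimensional attractors do occur for infinite energy solutions with non-decaying forces, but in a strip the dimension is again finite as soon as the force decays at infinity, see \cite{MZ} and the discussion in \cite{IPZ}. All these results suggest that a localized source of energy excites only finitely many degrees of freedom.

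They do not cover the exterior of an obstacle, where the spectrum of the Stokes operator reaches zero. Galdi \cite{G06} showed that \emph{stationary} flows past a three-dimensional body are determined by finitely many parameters. For the dynamics in a plane exterior domain, we know of no published answer in either direction. Even small data are not understood. In three dimensions, a small stationary flow of order $|x|^{-1}$ attracts its finite energy perturbations because of the Hardy inequality \cite{Hey,BM}. This inequality fails in the plane, and stability is known only in special cases, such as radial flows \cite{Gui}, circular flows around a disc with or without suction \cite{Mae,Hig}, and symmetric perturbations \cite{GY}.

We show that finite-dimensionality fails in every smooth plane exterior domain, at arbitrarily small Reynolds number. For every small $\eb>0$ we find smooth time-independent data of size $\eb$, either with $f=0$ or with $b=0$ and $f$ compactly supported, and a stationary solution $U$ of \eqref{NS} with $|U|\le C\eb/|x|$, whose linearization has real eigenvalues
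$$
\lambda_j=\exp\Big(-\frac{2(\pi j+\vartheta)}\eb+O(1)\Big)\quad\text{for all large }j\in\mathbb N,
$$
where $\vartheta$ is an absolute constant, see Theorem \ref{Th.spec}. Consequently, the finite energy perturbations of $U$ include a compact negatively invariant set of infinite topological dimension. This set lies in every set that attracts a neighbourhood of $U$, however weakly the attraction is understood, see Theorem \ref{Th.attr}.

Bounding the dimension from below by an instability index is the method of Babin and Vishik \cite{BV}. A large index is normally obtained from a large force. For instance, the recent construction \cite{KISZ} uses many forced vortices, each of them unstable. Our flows are slow on every spatial scale, and no force acts on the scales $\lambda_j^{-1/2}$ reached by the unstable modes. Their far field is an exact spiral solution of Guillod and Wittwer \cite{GW}. As in the works of Maekawa and Higaki \cite{Mae,Hig}, the part of a perturbation that matters is the one not controlled by the Hardy inequality, namely its mean value over circles. Their explicit resolvent formulas are not available for a spiral flow or a general obstacle. We show instead that this mean value approximately solves a system of two ordinary differential equations in the variable $\log|x|$, on an interval of length $\frac12|\log\lambda|$. The difficulty is that $\eb$ is fixed while this length tends to infinity. The errors do not accumulate because, in a frame turning with the spiral, the limit system is a saddle.

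Section \ref{s2} fixes the notation and constructs the stationary flows. The eigenvalues are found in Section \ref{s3}. In Section \ref{s4} we draw the consequences for attractors, in the exterior domain and in large bounded domains. Section \ref{s5} comments on the scope of the results.

\section{Preliminaries}\label{s2}

Let $\Ob\subset\R^2$ be a non-empty bounded open set with smooth boundary such that $\Omega=\R^2\setminus\overline\Ob$ is connected. Write $B_R=\{|x|<R\}$. After a translation and a scaling we may assume that $0\in\Ob$ and $\overline\Ob\subset B_1$. Unless stated otherwise, the constants $C$ and those implied by $O(\cdot)$ depend only on $\Ob$.

The $L^2$ norm and scalar product are denoted by $\|\cdot\|$ and $(\cdot,\cdot)$. We use polar coordinates $(r,\theta)$ with the frame $e_r,e_\theta$, and set $\langle x\rangle=\max\{1,|x|\}$, $\nabla^\perp=(\partial_2,-\partial_1)$,
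$$
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q(\alpha)=e^{\alpha J}.
$$
We fix a radial function $\eta\in C_0^\infty(B_2)$ equal to $1$ on $B_1$.

Let $H$ and $V$ be the closures of the solenoidal $C_0^\infty(\Omega)$ fields in $L^2$ and $H^1$, let $P$ be the orthogonal projection onto $H$, and let $A=-P\Delta$ be the Stokes operator, with $D(A)=V\cap H^2$. We also need the space
$$
\mathcal V=\{v\in H^1(\R^2)^2:\ \divv v=0,\ v\text{ is constant on }\Ob\}.
$$
The value of $v\in\mathcal V$ on $\Ob$ is denoted by $v_\Ob$. Extension by zero identifies $V$ with $\{v\in\mathcal V:v_\Ob=0\}$, and compactly supported fields are dense in $\mathcal V$, see \cite[Chapter III]{Galdi}.

The fundamental solution of the Stokes system is
$$
E(x)=\frac1{4\pi}\big(-I\log r+e_r\otimes e_r\big).
$$
That of the resolvent problem with parameter $\lambda>0$ is $E_\lambda(x)=E_1(\sqrt\lambda\,x)$, where $2\pi E_1=K_0(r)I-\nabla^2(K_0(r)+\log r)$ and $K_0$ is the modified Bessel function. The expansions of $K_0$ at zero and at infinity give
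\begin{equation}\label{kernel}
|\nabla E_\lambda|+\sqrt\lambda\,|E_\lambda|\le C|x|^{-1},\qquad
|\nabla^2E_\lambda|+\sqrt\lambda\,|\nabla E_\lambda|\le C|x|^{-2}.
\end{equation}

We use the following result of Guillod and Wittwer, see \cite[Theorem 1 and Section 4]{GW} with $n=2$, zero flux, $a=-\eb$ and the opposite sign of $\varphi$. For every small $\eb>0$ there is a $\pi$-periodic function $\varphi$ with zero mean such that
\begin{equation}\label{phi}
(1+\eb^2)\varphi''+4\varphi+\varphi^2=\mathrm{const},\qquad
\varphi(z)=4\sqrt6\,\eb\cos2z+O(\eb^2),
\end{equation}
and the field
\begin{equation}\label{spiral}
U^\eb=\frac1r\Big[\varphi(z)e_r+\eb\big(4+\varphi(z)\big)e_\theta\Big],\qquad z=\theta-\eb\log r,
\end{equation}
together with a single-valued pressure $p^\eb$, solves the unforced stationary Navier--Stokes equations in $\R^2\setminus\{0\}$. The constant $4\sqrt6$ will matter. It can be checked by inserting $\varphi=\alpha\cos2z+\frac{\alpha^2}{24}\cos4z+\dots$ in the equation, which gives $4\eb^2=\alpha^2/24$ to leading order. By \eqref{phi}, each derivative of $\varphi$ is $O(\eb)$. We have $U^\eb=\nabla^\perp\psi^\eb$ with $\psi^\eb=\Psi(z)-4\eb\log r$, where $\Psi$ is the periodic primitive of $\varphi$ with zero mean.

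\begin{proposition}\label{Prop.steady}
For every small $\eb>0$, problem \eqref{NS} has a stationary solution $U\in C^\infty(\overline\Omega)$ satisfying
\begin{equation}\label{U}
|U(x)-U^\eb(x)|\le C\eb|x|^{-3/2},\qquad|\nabla U(x)|\le C\eb|x|^{-2},
\end{equation}
for suitable data of each of the following two types:

{\rm(a)} $b=0$ and $f\in C_0^\infty(\Omega)$ is supported in $B_2$;

{\rm(b)} $f=0$ and $b$ is a smooth tangential field.

\noindent In both cases the $C^k$ norms of the data are at most $C_k\eb$ for every $k$.
\end{proposition}

\begin{proof}
For (a) we truncate the spiral, as in \cite{GW}. Take $U=\nabla^\perp((1-\eta)\psi^\eb)$ and $p=(1-\eta)p^\eb$, and define $f$ by the equation.

For (b) we look for $U=U^\eb+v$ with $[v]:=\sup_\Omega|x|^{3/2}|v|<\infty$. Let
$$
\Sigma=U^\eb\otimes v+v\otimes U^\eb+v\otimes v.
$$
Extend $\Sigma$ into $\Ob$ by Stein's extension operator \cite{Stein}, followed by a cut-off vanishing near the origin. Then $|\Sigma|\le\kappa|x|^{-5/2}$ with $\kappa=C(\eb+[v])[v]$. Put
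$$
\tilde v_i(x)=-\sum_{j,k}\int_{\R^2}\big(\partial_kE_{ij}(x-y)-\partial_kE_{ij}(x)\big)\Sigma_{jk}(y)\,dy.
$$
This field solves the Stokes system with the force $-\divv\Sigma$ in $\R^2\setminus\{0\}$ and has zero flux through $\partial\Omega$. The kernel is bounded by $C|y||x|^{-2}$ for $|y|<|x|/2$ and by $C(|x-y|^{-1}+|x|^{-1})$ elsewhere, so $[\tilde v]\le C\kappa$. By the Calder\'on--Zygmund inequality, the $W^{1,4}$ norm of $\tilde v$ near $\partial\Omega$ obeys the same bound.

Let $h$ be the decaying harmonic function in $\Omega$ with $\partial_nh=-(U^\eb+\tilde v)\cdot n$. These Neumann data have zero integral, so $h$ exists, belongs to $W^{2,4}$ near the boundary and satisfies $|\nabla h|\le C(\eb+\kappa)|x|^{-2}$. Thus
$$
[\tilde v+\nabla h]\le C\eb+C(\eb+[v])[v].
$$
The same estimates for differences show that $v\mapsto\tilde v+\nabla h$ is a contraction of the ball $[v]\le2C\eb$ if $\eb$ is small. For its fixed point, $U$ solves the unforced equations and $U\cdot n=0$ on $\partial\Omega$. We set $b=U|_{\partial\Omega}$.

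Finally, the map gains one derivative in the local spaces $W^{k,4}$, which are algebras for $k\ge1$. Hence $U$ is smooth up to the boundary, with all local norms $O(\eb)$. The same bootstrap on rescaled annuli gives the bound for $\nabla U$.
\end{proof}

From now on $U$ is either of these flows, extended by zero to $\Ob$. Note that $|U|\le C\eb/\langle x\rangle$. For $u=U+w$, problem \eqref{NS} becomes
\begin{equation}\label{pert}
\partial_tw=\mathcal Lw-P(w,\nabla)w,\qquad
\mathcal Lw=-Aw-P\big((U,\nabla)w+(w,\nabla)U\big),
\end{equation}
with $D(\mathcal L)=D(A)$. Since $U\in W^{1,\infty}(\Omega)$, the usual two-dimensional theory \cite{Tem} shows that \eqref{pert} is globally well posed in $H$. We denote its solution semigroup by $S(t)$.

\section{Key spectral result}\label{s3}

This section is devoted to the following theorem, on which everything else rests.

\begin{theorem}\label{Th.spec}
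There are $\eb_0=\eb_0(\Ob)>0$ and an absolute constant $\vartheta$ such that, for $0<\eb\le\eb_0$ and every integer $j\ge j_0(\eb)$, the operator $\mathcal L$ has an eigenvalue $\lambda_j>0$ with
\begin{equation}\label{law}
\Big|\log\lambda_j+\frac{2(\pi j+\vartheta)}\eb\Big|\le C.
\end{equation}
In particular, $\mathcal L$ has infinitely many positive eigenvalues.
\end{theorem}

\begin{proof}
We relax the no-slip condition by allowing an unknown constant velocity on the obstacle, and prescribe a total force instead. Let
$$
\lambda=e^{-2L},\quad L\ge1,\qquad a_\lambda(w,v)=\lambda(w,v)+(\nabla w,\nabla v),
$$
with integrals over $\R^2$. Given $F\in\R^2$, we look for $w\in\mathcal V$ such that
\begin{equation}\label{aux}
a_\lambda(w,v)=F\cdot v_\Ob+(G,\nabla v)\quad\text{for all }v\in\mathcal V,
\end{equation}
where
\begin{equation}\label{G}
G=U\otimes w+w\otimes U.
\end{equation}
Suppose that $F\ne0$ and $w_\Ob=0$. Then $w$ is a non-zero element of $V$. Taking $v\in V$ and using $\divv G\in L^2(\Omega)$, we see that $w\in D(A)$ and $\mathcal Lw=\lambda w$. It is therefore enough to find values of $L$ at which the map $F\mapsto w_\Ob$ has a kernel. We do this in five steps. No constant below depends on $L$ or $\eb$.

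\subsection*{Step 1. A weighted estimate for the Stokes problem}
For $t\ge0$, let
$$
\rho_t(x)=\exp\big(-\tfrac12\big|\log\langle x\rangle-t\big|\big).
$$

\begin{lemma}\label{Lem.weight}
If $w\in\mathcal V$ solves \eqref{aux} with an arbitrary matrix field $G\in L^2(\R^2)$, then
\begin{equation}\label{weight}
\|\rho_t\nabla w\|+\sqrt\lambda\,\|\rho_tw\|\le C\big(|F|+\|\rho_tG\|\big),\qquad t\ge0.
\end{equation}
\end{lemma}

\begin{proof}
The field $\mathcal R_\lambda G=-E_\lambda*\divv G$ is the solenoidal $H^1$ solution of $a_\lambda(\cdot,v)=(G,\nabla v)$ for all solenoidal $v\in H^1(\R^2)$. The operators $\nabla\mathcal R_\lambda$ and $\sqrt\lambda\,\mathcal R_\lambda$ have norm at most $1$ in $L^2$. By \eqref{kernel}, their kernels are bounded by $C|x-y|^{-2}$ off the diagonal. Let $D_0=B_1$ and $D_k=B_{e^k}\setminus B_{e^{k-1}}$ for $k\ge1$. The norms of these operators from $L^2(D_k)$ to $L^2(D_l)$ are then at most $Ce^{-|k-l|}$, while $\rho_t$ changes between $D_k$ and $D_l$ by a factor of at most $Ce^{|k-l|/2}$. Young's inequality for sequences gives, as in \cite{St57},
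\begin{equation}\label{whole}
\|\rho_t\nabla\mathcal R_\lambda G\|+\sqrt\lambda\,\|\rho_t\mathcal R_\lambda G\|\le C\|\rho_tG\|.
\end{equation}
Take $\chi\in C_0^\infty(\Ob)$ with integral $1$ and put $w_0=E_\lambda*(\chi F)+\mathcal R_\lambda G$. By \eqref{kernel}, \eqref{whole} and the bound $\|\rho_t/\langle x\rangle\|\le C$, estimate \eqref{weight} holds for $w_0$. Moreover, $h=w-w_0$ is $a_\lambda$-orthogonal to $\mathcal V$.

For solenoidal $v\in H^1(\R^2)$, let $\bar v$ be its mean over $B_2$, let $\psi$ be the stream function of $v-\bar v$ with zero mean over $B_2$, and set $Tv=\nabla^\perp(\eta\psi)$. Then
$$
v-Tv\in\mathcal V,\qquad\|Tv\|_{H^1}\le C\|\nabla v\|_{L^2(B_2)}.
$$
Since $h+Tw_0\in\mathcal V$, we have $a_\lambda(h,h)=-a_\lambda(h,Tw_0)$. As $\lambda\le1$, this yields $a_\lambda(h,h)^{1/2}\le C\|\nabla w_0\|_{L^2(B_2)}$. Hence, for every solenoidal $v$,
$$
|a_\lambda(h,v)|=|a_\lambda(h,Tv)|\le C\|\nabla w_0\|_{L^2(B_2)}\|\nabla v\|_{L^2(B_2)}.
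$$
By the Riesz theorem, $h=\mathcal R_\lambda G_0$, where $G_0$ vanishes outside $B_2$ and $\|G_0\|\le C\|\nabla w_0\|_{L^2(B_2)}$. The weight $\rho_t$ varies by a bounded factor on $B_2$, so $\|\rho_tG_0\|\le C\|\rho_t\nabla w_0\|$. A second use of \eqref{whole} proves the lemma.
\end{proof}

\subsection*{Step 2. Control by the circular means}
Let $w$ solve \eqref{aux}, \eqref{G}. For $0\le s\le L$, denote by $W(s)\in\R^2$ the mean value of $w$ over the circle $|x|=e^s$, and set
$$
N(s)=|F|+\|\rho_s\nabla w\|+\sqrt\lambda\,\|\rho_sw\|+\|\rho_sG\|.
$$
For a bounded function $g$ on $[0,L]$ we write
$$
g^*(t)=\sup_{0\le s\le L}e^{-|s-t|/4}|g(s)|,\qquad 0\le t\le L.
$$
Note that $g^{**}=g^*$. Lemma \ref{Lem.weight} gives
$$
N(t)\le C|F|+C\eb\|\rho_tw/\langle x\rangle\|.
$$
We estimate the last norm in three regions. For $|x|\ge e^L$ we use $|x|^{-1}\le\sqrt\lambda$. For $1\le|x|\le e^L$ we apply the Wirtinger inequality to $w-W$ on each circle. In $B_1$ we use $\|w\|_{L^2(B_1)}\le C(|W(0)|+\|\nabla w\|_{L^2(B_1)})$. This gives
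$$
\|\rho_tw/\langle x\rangle\|^2\le CN(t)^2+Ce^{-t}|W(0)|^2+C\int_0^Le^{-|s-t|}|W(s)|^2\,ds,
$$
and the last two terms are at most $CW^*(t)^2$. For small $\eb$ we conclude that
\begin{equation}\label{NW}
N(t)\le C\big(|F|+\eb W^*(t)\big),\qquad0\le t\le L.
\end{equation}

\subsection*{Step 3. A differential equation for the means}
Let $m$ be one of the two coordinate unit vectors. Cutting off the stream function and the pressure of the Stokes solution $Em$ by $1-\eta$, we obtain a smooth solenoidal field $v_0$ and a smooth function $q_0$. They vanish in $B_1$ and coincide with $Em$ and its pressure outside $B_2$. The field $\zeta_0=-\Delta v_0+\nabla q_0$ is supported in $B_2\setminus B_1$, and $\int\zeta_0\,dx=m$. For $0\le s\le L$ put
$$
v_s(x)=v_0(e^{-s}x)-\frac{s\,m}{4\pi},\qquad\zeta_s(x)=e^{-2s}\zeta_0(e^{-s}x).
$$
Then $v_s=Em$ for $|x|\ge2e^s$. Therefore $v=v_s-v_0$ has compact support and belongs to $\mathcal V$, with $v_\Ob=-sm/4\pi$. We insert it in \eqref{aux} and examine each term.

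First, $(\nabla w,\nabla v)=(w,\zeta_s)-(w,\zeta_0)$. The Poincar\'e and trace inequalities in the annulus $e^s<|x|<2e^s$ give
\begin{equation}\label{trace}
\big|(w,\zeta_s)-m\cdot W(s)\big|+\int_0^{2\pi}|w(e^s,\theta)-W(s)|\,d\theta\le CN(s).
\end{equation}
Second, $|v|\le C(1+s-\log\langle x\rangle)$ in $B_{2e^s}$, so that $\|v/\rho_s\|\le Ce^s$ and
$$
\lambda|(w,v)|\le C\sqrt\lambda\,e^sN(s)\le CN(s).
$$
Third, let $g_s=\nabla v_s-\mathbf 1_{\{|x|>e^s\}}\nabla(Em)$. This matrix field is supported in the closure of the same annulus and $\|g_s\|=\|g_0\|$, so $|(G,g_s)|\le CN(s)$. Also,
$$
\nabla v=g_s-g_0-\mathbf 1_{\{1<|x|<e^s\}}\nabla(Em).
$$
Define $X(s)\in\R^2$ by its two components
$$
m\cdot X(s)=(w,\zeta_0)-(G,g_0)-\frac{s\,m\cdot F}{4\pi}-\int_{1<|x|<e^s}G:\nabla(Em)\,dx.
$$
Then \eqref{aux} and the three observations above show that $|W(s)-X(s)|\le CN(s)$. By \eqref{NW}, $W^*\le X^*+C|F|+C\eb W^*$. Absorbing the last term, we arrive at
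\begin{equation}\label{NX}
|W(s)-X(s)|+N(s)\le C\big(|F|+\eb X^*(s)\big).
\end{equation}
Since $e^{-L}=\sqrt\lambda$, the trace inequality gives $|W(L)|\le CN(L)$. The Poincar\'e and trace inequalities in $B_1$ give $|w_\Ob-W(0)|\le CN(0)$. Hence
\begin{equation}\label{ends}
\begin{aligned}
|X(L)|&\le C\big(|F|+\eb X^*(L)\big),\\
|w_\Ob-X(0)|&\le C\big(|F|+\eb X^*(0)\big).
\end{aligned}
\end{equation}

We now differentiate $X$. A direct computation gives
$$
\nabla(Em)+\nabla(Em)^{\top}=\frac{m\cdot e_r}{2\pi r}\big(I-2e_r\otimes e_r\big).
$$
Together with \eqref{G}, this yields
\begin{equation}\label{exact}
X'(s)=-\frac F{4\pi}+\frac1{2\pi}\int_0^{2\pi}r\,(U_rw_r-U_\theta w_\theta)\,e_r\,d\theta,\qquad r=e^s.
\end{equation}
By \eqref{phi}, \eqref{spiral} and \eqref{U},
$$
rU=4\sqrt6\,\eb\cos\big(2(\theta-\eb s)\big)\,e_r+4\eb\,e_\theta+O(\eb^2+\eb e^{-s/2}).
$$
By \eqref{trace} and \eqref{NX}, replacing $w$ in \eqref{exact} by the constant vector $X(s)$ causes an error of at most $C\eb(|F|+\eb X^*(s))$. The remaining averages are
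\begin{gather*}
\frac1{2\pi}\int_0^{2\pi}\cos\big(2(\theta-\alpha)\big)\,e_r(e_r\cdot X)\,d\theta=\frac14Q(\alpha)ZQ(-\alpha)X,\\
\frac1{2\pi}\int_0^{2\pi}e_r(e_\theta\cdot X)\,d\theta=-\frac12JX.
\end{gather*}
We have thus obtained the equation
\begin{equation}\label{ode}
X'=-\frac F{4\pi}+\eb\big(\sqrt6\,Q(\eb s)ZQ(-\eb s)+2J\big)X+\mathcal E(s),
\end{equation}
where
\begin{equation}\label{err}
|\mathcal E(s)|\le C\eb\big(|F|+\eb X^*(s)+e^{-s/2}|X(s)|\big).
\end{equation}

\subsection*{Step 4. Solvability of the relaxed problem}
Let $F=0$. Then \eqref{ode} and \eqref{err} give
$$
|X'(s)|\le C\eb X^*(s)\le C\eb e^{(L-s)/4}X^*(L).
$$
Integrating from $L$ and using \eqref{ends}, we find $|X(s)|\le C\eb e^{(L-s)/4}X^*(L)$, that is, $X^*(L)\le C\eb X^*(L)$. For small $\eb$ this forces $X=0$, and then $w=0$ by \eqref{NX}.

The map $w\mapsto G$ is compact from $\mathcal V$ to $L^2$, because $U$ is bounded and tends to zero at infinity. By the Fredholm alternative, problem \eqref{aux}, \eqref{G} has a unique solution for all $F$ and all $L\ge1$, and this solution depends continuously on $L$. We may therefore define a continuous real $2\times2$ matrix $M(L)$ by
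$$
M(L)\xi=w_\Ob,\qquad\text{where }F=-4\pi\eb\,\xi.
$$

\subsection*{Step 5. Completion of the proof}
In the rotating frame $Y(s)=Q(-\eb s)X(s)$, equation \eqref{ode} reads
$$
Y'=\eb BY+\eb Q(-\eb s)\xi+Q(-\eb s)\mathcal E,\qquad B=\sqrt6\,Z+J.
$$
The matrix $B$ has zero trace and $B^2=5I$, so its eigenvalues are $\pm\beta$ with $\beta=\sqrt5$. Choose unit vectors $\ell_\pm$ with $B^\top\ell_\pm=\pm\beta\ell_\pm$, and put
$$
p_\pm=(J\mp\beta I)^{-1}\ell_\pm\ne0,\qquad
y_\pm(s)=\ell_\pm\cdot Y(s)-p_\pm\cdot Q(-\eb s)\xi.
$$
The derivative of $p\cdot Q(-\eb s)\xi$ is $\eb\,(Jp)\cdot Q(-\eb s)\xi$, and therefore
\begin{equation}\label{diag}
y_\pm'=\pm\eb\beta y_\pm+\ell_\pm\cdot Q(-\eb s)\mathcal E.
\end{equation}

Let $\xi$ be any unit vector with
\begin{equation}\label{shoot}
\ell_-\cdot M(L)\xi=0.
\end{equation}
Such a vector exists, since this is one linear condition in $\R^2$. Set $\Lambda=1+\max_{[0,L]}|X|$. By \eqref{ends} and \eqref{err},
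$$
|\ell_-\cdot Y(0)|+|Y(L)|\le C\eb\Lambda,\qquad
|\mathcal E(s)|\le C(\eb^2+\eb e^{-s/2})\Lambda.
$$
We integrate the equation for $y_-$ forward from $0$ and the equation for $y_+$ backward from $L$. Each is damped at the rate $\eb\beta$ in the direction of integration, so
\begin{equation}\label{duh}
\begin{aligned}
y_-(s)&=e^{-\eb\beta s}y_-(0)+O(\eb\Lambda),\\
y_+(s)&=e^{-\eb\beta(L-s)}y_+(L)+O(\eb\Lambda),
\end{aligned}
\end{equation}
uniformly in $s$ and $L$. Since $|y_-(0)|+|y_+(L)|\le C+C\eb\Lambda$, we get $\Lambda\le C+C\eb\Lambda$. Thus $\Lambda\le C$ for small $\eb$.

Now let $L\ge L_0:=\eb^{-1}|\log\eb|$, so that $e^{-\eb\beta L}\le\eb$. Then \eqref{duh} gives $y_-(L)=O(\eb)$ and $y_+(0)=O(\eb)$. In view of \eqref{ends}, this means that
\begin{equation}\label{two}
p_-\cdot Q(-\eb L)\xi=O(\eb),\qquad
\ell_+\cdot M(L)\xi=p_+\cdot\xi+O(\eb).
\end{equation}
By the first relation, every unit solution of \eqref{shoot} lies within $C\eb$ of one of the vectors $\pm Q(\eb L)Jp_-/|p_-|$. In particular, the linear form in \eqref{shoot} is not zero. Its kernel is a line depending continuously on $L$, spanned by a continuous unit vector
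$$
\xi(L)=Q(\eb L)Jp_-/|p_-|+O(\eb).
$$
By the second relation in \eqref{two}, the continuous function $D(L)=\ell_+\cdot M(L)\xi(L)$ satisfies
\begin{equation}\label{sine}
D(L)=|p_+|\sin(\eb L-\vartheta)+O(\eb),\qquad L\ge L_0,
\end{equation}
where $\vartheta$ depends only on the directions of $p_+$ and $p_-$.

Fix a large constant $C_1$ and then take $\eb_0$ small. For all large $j$, the function $D$ has opposite signs at the endpoints of the interval
$$
I_j=\big\{L:\ |L-(\pi j+\vartheta)/\eb|\le C_1\big\},
$$
and these intervals are disjoint. Hence $D(L_j)=0$ for some $L_j\in I_j$. Together with \eqref{shoot}, this gives $M(L_j)\xi(L_j)=0$. So $\lambda_j=e^{-2L_j}$ is an eigenvalue of $\mathcal L$, and it satisfies \eqref{law}.
\end{proof}

\begin{remark}\label{Rem.det}
The determinant of $M(L)$ also has opposite signs at the endpoints of $I_j$. Indeed, use the basis $\xi(L),J\xi(L)$ in the source and the coordinates $\ell_+,\ell_-$ in the target. The matrix is then triangular, with diagonal entries $D(L)$ and $\ell_-\cdot M(L)J\xi(L)$. The second entry is continuous and does not vanish for $L\ge L_0$.
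\end{remark}

\section{Attractors and the limit of large domains}\label{s4}

We now return to the nonlinear problem, with $\eb\le\eb_0$ fixed. In unbounded domains attraction is often understood in a weak or local sense, so we use a definition that covers all the usual choices.

\begin{definition}\label{Def.attr}
Let $\mathcal T$ be a Hausdorff topology on $H$ that is not stronger than the norm topology, for example the norm topology, the weak topology or that of $L^2_{loc}$. A set $\mathcal A\subset H$ is \emph{locally attracting} if there is a ball $\mathcal B$ of $V$ centred at zero such that every $\mathcal T$-open set containing $\mathcal A$ contains $S(t)\mathcal B$ for all large $t$.
\end{definition}

Neither compactness nor invariance is required. Any strong, weak or locally compact global attractor, exponential attractor or inertial manifold would be locally attracting.

\begin{theorem}\label{Th.attr}
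Let $U$ be either of the flows of Proposition \ref{Prop.steady}. Every ball of $V$ centred at zero contains a set $\mathcal K$, compact in $V$, with the following properties:

{\rm1)} every point of $\mathcal K$ is the value at $t=0$ of a solution of \eqref{pert} that stays in $\mathcal K$ for $t\le0$ and tends to zero as $t\to-\infty$, so that $\mathcal K\subset S(t)\mathcal K$ for all $t\ge0$;

{\rm2)} for every $n$, the set $\mathcal K$ contains a homeomorphic image of the closed $n$-dimensional ball.

\noindent Moreover, for any topology $\mathcal T$ as above, every locally attracting set contains topological balls of all dimensions. In particular, it admits no continuous injection into a finite-dimensional manifold, and its Hausdorff and fractal dimensions are infinite in any metric inducing its topology.
\end{theorem}

\begin{proof}
By \eqref{U}, the operator $\mathcal L+A$ is compact from $D(A)$ to $H$. Hence $\mathcal L$ generates an analytic semigroup, and its spectrum outside $(-\infty,0]$ consists of isolated eigenvalues of finite multiplicity. Only finitely many of them lie in any half-plane $\operatorname{Re}\lambda\ge\sigma>0$.

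Fix $n$. The constants in this proof may depend on $n$ and $U$. By Theorem \ref{Th.spec}, we can choose $\sigma>0$ such that there is no spectrum on the line $\operatorname{Re}\lambda=\sigma$ and at least $n$ eigenvalues lie to its right. Let $\Pi$ be the spectral projection onto this part of the spectrum. It is real and has finite rank at least $n$.

We construct the corresponding unstable manifold by the Lyapunov--Perron method, see \cite{Henry}. The space $\mathcal X=D((1+A)^{3/4})$ is embedded in $V\cap L^\infty$, so $\mathcal N(w)=-P(w,\nabla)w$ is a bounded quadratic map from $\mathcal X$ to $H$. For some $\gamma>0$ and all $t>0$,
\begin{gather*}
\|e^{-t\mathcal L}\Pi\|_{H\to\mathcal X}\le Ce^{-(\sigma+\gamma)t},\\
\|e^{t\mathcal L}(1-\Pi)\|_{H\to\mathcal X}\le Ct^{-3/4}e^{(\sigma-\gamma)t}.
\end{gather*}
For $\phi\in\Pi H$ and $t\le0$ consider the equation
\begin{multline*}
w(t)=e^{t\mathcal L}\phi-\int_t^0e^{(t-\tau)\mathcal L}\Pi\mathcal N(w(\tau))\,d\tau\\
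+\int_{-\infty}^te^{(t-\tau)\mathcal L}(1-\Pi)\mathcal N(w(\tau))\,d\tau.
\end{multline*}
The integrals define a bounded quadratic map on the space of continuous functions with the norm $\sup_{t\le0}e^{-\sigma t}\|w(t)\|_{\mathcal X}$. For small $\phi$ the contraction principle gives a solution $w_\phi$ of \eqref{pert} on $(-\infty,0]$. It is Lipschitz in $\phi$ with respect to this norm and satisfies
$$
\|w_\phi(t)\|_{\mathcal X}\le Ce^{\sigma t}\|\phi\|,\qquad\Pi w_\phi(0)=\phi.
$$
Hence, for small $\delta_n>0$, the set
$$
\mathcal K_n=\{w_\phi(t):\ \|\phi\|\le\delta_n,\ t\le0\}
$$
contains zero, is compact in $V$ and has property 1). The map $\phi\mapsto w_\phi(0)$ embeds in it a ball of dimension at least $n$. Choose $\delta_n$ so small that $\mathcal K_n\subset\frac1n\mathcal B$, where $\mathcal B$ is the given ball of $V$. Then $\mathcal K=\bigcup_n\mathcal K_n$ is compact and has both properties.

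Let $\mathcal A$ be locally attracting, and take $\mathcal K\subset\mathcal B$ with $\mathcal B$ as in Definition \ref{Def.attr}. Then $\mathcal K\subset S(t)\mathcal B$ for all $t\ge0$. If some $w\in\mathcal K$ did not belong to $\mathcal A$, the open set $H\setminus\{w\}$ would contain $\mathcal A$ but none of the sets $S(t)\mathcal B$. So $\mathcal K\subset\mathcal A$. Finally, on the compact set $\mathcal K$ the Hausdorff topology $\mathcal T$ coincides with that of $V$.
\end{proof}

The phenomenon is also seen in bounded domains. Let $\Omega_R=\Omega\cap B_R$, and let $\mathcal A_R$ be the global attractor of \eqref{NS} in $\Omega_R$ with zero velocity on the whole boundary. It is compact and finite-dimensional, and it contains the unstable manifolds of all stationary solutions \cite{BV,Tem}.

\begin{theorem}\label{Th.bounded}
Let $\Ob=-\Ob$, let $\eb$ be small, and let $f$ be the force constructed in Proposition {\rm\ref{Prop.steady}(a)}, which does not depend on $R$. Then the topological dimension of $\mathcal A_R$ tends to infinity as $R\to\infty$, although all solutions satisfy, uniformly in $R\ge4$,
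\begin{equation}\label{diss}
\limsup_{t\to\infty}\frac1t\int_0^t\|\nabla u(\tau)\|^2\,d\tau\le C\eb^2.
\end{equation}
\end{theorem}

\begin{proof}
The Poincar\'e inequality in $\Omega\cap B_2$ gives $|(f,u)|\le C\eb\|\nabla u\|$, so \eqref{diss} follows from the energy identity.

We first construct stationary solutions converging to $U$. Since $\Psi$ is $\pi$-periodic, $U$ is odd: $U(-x)=-U(x)$. Let $\tilde U=U$ in $B_{R/2}$ and
$$
\tilde U=\nabla^\perp\big(\eta(2x/R)(\psi^\eb+4\eb\log R)\big)\quad\text{for }|x|\ge R/2.
$$
This odd field vanishes outside $B_R$ and satisfies $|\tilde U|+|x||\nabla\tilde U|\le C\eb/|x|$. The field $U_R=\tilde U+h$ is a stationary solution in $\Omega_R$ if the solenoidal field $h\in H^1_0(\Omega_R)$ satisfies
\begin{multline*}
(\nabla h,\nabla v)-(h\otimes h+\tilde U\otimes h+h\otimes\tilde U,\nabla v)\\
=\big(\tilde U\otimes\tilde U-U\otimes U-\nabla(\tilde U-U),\nabla v\big)
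\end{multline*}
for all solenoidal $v\in H^1_0(\Omega_R)$. The right-hand side is bounded by $CR^{-1}\|\nabla v\|$. An odd field has zero mean on every circle about the origin, so $\|h/|x|\|\le\|\nabla h\|$ for odd $h$. Taking $v=h$, we get the a priori bound $\|\nabla h\|\le C/R$ for small $\eb$. The Galerkin method in the odd subspace gives a solution with this bound. For even $v$ the identity holds by parity. By the Poincar\'e and Ladyzhenskaya inequalities, $\|h\|_{L^4}^2\le CR\|\nabla h\|^2\le C/R$. Thus, after extension by zero, $U_R\to U$ in $L^4(\R^2)$.

Next, consider \eqref{aux}, \eqref{G} with $U$ replaced by $U_R$ and $\mathcal V$ by its subspace of fields vanishing outside $B_R$. Let $w_k$ be solutions, bounded in $H^1$, that correspond to $R_k\to\infty$, to forces $F_k\to F$ and to values of the parameter converging to some $L\ge1$. Along a subsequence, $w_k\rightharpoonup w$ in $H^1$. Since $U_{R_k}\to U$ in $L^4$, the matrix fields \eqref{G} converge strongly in $L^2$. By the density of compactly supported fields, $w$ solves the original problem \eqref{aux}, \eqref{G}. Testing the equations with $w_k$ and $w$ shows that the convergence is strong in $H^1$.

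By the uniqueness proved in Step 4, it is therefore impossible that $\|w_k\|_{H^1}=1$ and $F_k\to0$. Hence, for $L$ in a compact interval and all large $R$, the ratio $\|w\|_{H^1}/|F|$ is uniformly bounded and the truncated problem is uniquely solvable. The corresponding matrices $M_R(L)$ are continuous in $L$, and by the same argument they converge to $M(L)$ uniformly on that interval.

Given $n$, Remark \ref{Rem.det} now shows that $\det M_R$ has at least $n$ zeros for all large $R$. So the linearization at $U_R$ in $\Omega_R$ has at least $n$ distinct positive eigenvalues. As in the proof of Theorem \ref{Th.attr}, the unstable set of $U_R$ contains an $n$-dimensional ball, and so does $\mathcal A_R$.
\end{proof}

\section{Extensions and concluding remarks}\label{s5}

\subsection{The mechanism}
The proof of Theorem \ref{Th.spec} uses only \eqref{U}, so it applies to every stationary flow with this far field. Two facts are decisive. The strain of the spiral exceeds the rotation left in the turning frame ($\sqrt6>1$), which makes $B$ hyperbolic. The force $F$, on the other hand, is the same on all scales by conservation of momentum, so it rotates uniformly in that frame. A new eigenvalue appears with each half-turn of the spiral between the obstacle and the distance $\lambda^{-1/2}$. The geometric law \eqref{law} resembles that of the Efimov states in quantum mechanics \cite{Ef}, which also come from a scale-invariant long-range interaction.

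\subsection{Stability of small stationary flows}
By Theorem \ref{Th.attr}, the flow $U$ is nonlinearly unstable in $H$. Thus the smallness of $\sup|x||U(x)|$ does not imply stability outside any smooth plane obstacle, even with an impermeable wall. The flow in Theorem \ref{Th.bounded} is nevertheless stable under odd perturbations, since the Hardy inequality holds for them and their energy decreases. Symmetry assumptions of the kind made in \cite{GY} can therefore change the answer.

\subsection{Observation in a small region}
In case (b) of Proposition \ref{Prop.steady} there is no force, and the solutions $u=U+w$ with $w\in\mathcal K$ are real analytic in $x\in\Omega$ by \cite{Kah}. Restriction to any disc in $\Omega$ is then injective on the compact set $\mathcal K$, hence a homeomorphism onto its image. All the degrees of freedom are thus already present in the velocity field on that disc.

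\subsection{What is not covered}
Our results concern Hopf's conjecture in its attractor form. The solutions starting in $\mathcal K$ exist for all positive times, but we do not prove that they remain bounded in $H$, and we make no claim about their individual $\omega$-limit sets. The proof needs an obstacle, which exerts the force $F$, and a fluid at rest at infinity. It gives no information on the whole plane or on the flow past a body with a non-zero velocity at infinity.

\end{document}
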